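# Two-dimensional sandpiles can be predicted in subpolynomial space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moore and Nilsson proved that predicting the Abelian sandpile is P-complete in dimensions three and higher, and asked about dimension two. We show that sandpiles on planar graphs can be stabilized in space $2^{O((\log n)^{2/3})}=n^{o(1)}$. The two-dimensional problem is therefore not P-complete unless every time-$t$ computation can be simulated in space $t^{o(1)}$. We also place the two-dimensional recurrence and avalanche problems in $\mathrm{NC}^2$.

## 1. Introduction

A *sandpile* is a connected undirected multigraph with a sink and with $\sigma(v)$ chips on each other vertex $v$. A non-sink vertex holding at least $\deg v$ chips may topple, sending one chip along each edge. The final configuration does not depend on the order of topplings. Neither does the *odometer*, which counts the topplings at each vertex.

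We call the sandpile *planar* if the graph without its sink is planar. Edges and chips are given in unary, and $n$ is the input length. Finite piles on $\mathbb Z^2$ are included, since their sand travels only polynomially far [FP].

Magnien [Ma] compared the expressive power of chip-firing models through their lattices of reachable configurations. Pham and Phan [PP] later characterized these lattices. We address the computational form of the question: how hard is it to find the top of the lattice, the final configuration?

### Previous results

Moore and Nilsson [MN] showed that prediction on $\mathbb Z^d$ is in NC for $d=1$ and P-complete for $d\ge3$. They also showed that recognizing recurrent configurations is P-complete for $d\ge 3$. For $d=2$ they left open whether prediction is P-complete.

Acyclic planar monotone circuits can be evaluated in NC [Ya, DK]. As [MN] observe, sandpiles differ in two ways: signals travel in both directions, and a site can topple polynomially many times. Gajardo and Goles [GG] excluded crossing gadgets for one-chip signals, which leaves other encodings open. NC algorithms are known for some restricted piles whose sites topple at most once [GMP].

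The two-dimensional problem is the central question of the survey [FP], and is still listed as open in 2026 [CLP, MR]. The related two-dimensional majority rule was recently shown to be P-complete [MR]. Lupercio [Lu] proved decidability of vertex prediction for infinite periodic piles on $\mathbb Z^2$ with finite additions.

### New results

**Theorem A.** The odometer and final configuration of a planar sandpile can be computed in deterministic space $2^{O((\log n)^{2/3})}$.

By [Bo], a bound of the same form holds for uniform circuit depth.

**Corollary B.** If sandpile prediction on $\mathbb Z^2$ is P-hard under logspace or NC reductions, then $\mathrm P\subseteq\mathrm{DSPACE}(2^{O((\log n)^{2/3})})$.

This follows by composing the reduction with Theorem A. The inclusion would give $\mathrm{TIME}(t)\subseteq\mathrm{SPACE}(t^{o(1)})$ by padding, whereas Williams' simulation [Wi] uses space $O(\sqrt{t\log t})$. It would also give $\mathrm P\ne\mathrm{PSPACE}$ by the space hierarchy theorem. An unconditional disproof of P-completeness would separate P from logspace.

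**Theorem C.** The following problems are in $\mathrm{NC}^2$:

1. deciding whether a configuration on a box in $\mathbb Z^2$ is recurrent;
2. the avalanche problem of [FP] on $\mathbb Z^2$: does a given site topple when one chip is added at the corner of a stable square configuration?

The following problems are in $\mathrm{NC}^3$:

3. computing the final configuration of a chip-firing game on a planar digraph that is *simple* in the sense of [Ma], meaning that each vertex fires at most once;
4. deciding whether an arbitrary planar sandpile stabilizes to a given configuration.

The key to Theorem A is Proposition 5. For any family of solutions on a planar region with few holes, every vertex is joined to the boundary by a path on which the whole family has a coarse description of $O(\log^3 n)$ bits. Cutting along such paths produces a short list containing a coarse approximation to the odometer. A recursion then makes the approximation exact.

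Logarithms are binary. We freely use that connectivity, spanning trees, shortest paths and planar embeddings are computable in $\mathrm{NC}^2$, and hence in polylogarithmic space; see [AM, Re].

## 2. Networks

Write $[0,a]=\{0,\dots,a\}$. A *network of height $a$* on a graph $G=(V,E)$ is a map $F:[0,a]^V\to[0,a]^V$ such that:

* $F(w)(v)$ depends only on the values of $w$ at $v$ and its neighbours;
* for each integer $c\ge0$, if $w\le w'+c$ then $F(w)\le F(w')+c$.

By locality, the second property at $v$ needs its hypothesis only at $v$ and its neighbours. Since $F$ is monotone, it has a least fixed point $u$, which is also the least $w$ with $F(w)\le w$.

**Theorem 1.** Suppose an input of length $n$ describes a planar graph of polynomial size and a network on it of polynomial height, with $F$ computable in polylogarithmic space. Then $u$ can be computed in space $2^{O((\log n)^{2/3})}$.

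*Deduction of Theorem A.* Let $m(v,x)$ count the edges between non-sink vertices $v$ and $x$. By the least action principle [FLP], the odometer is the least integer $w\ge0$ with $F(w)\le w$, where

$$F(w)(v)=\Big\lfloor \frac{\sigma(v)+\sum_x m(v,x)\,w(x)}{\deg v}\Big\rfloor. \tag{1}$$

Both network properties hold, because $\sum_x m(v,x)\le\deg v$.

Suppose there are $C$ chips. Each upper level set of the odometer has net outflow at most $C$, so the odometer changes by at most $C$ along an edge. We may therefore truncate $F$ at height $C|V|$. The odometer determines the final configuration. ∎

### Clamping and approximation

For $\ell\le h$ in $[0,a]^V$, let $\mathrm{Sol}(\ell,h)$ be the least fixed point of

$$F_{\ell,h}(w)=\max(\ell,\min(F(w),h)).$$

Computing it is again a network problem, on the vertices where $\ell<h$ and of height $\max(h-\ell)$. The new network is $y\mapsto F_{\ell,h}(\min(\ell+y,h))-\ell$.

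Let $1\le s\le a$. A function $f:A\to[0,s]$, where $A\subseteq V$, is *$s$-correct* if

$$f\le u\le f+a-s\quad\text{on }A.$$

For $U\subseteq V$, let $\partial U$ be its set of outside neighbours. The *extension* of $\xi:\partial U\to[0,s]$ is $\mathrm{Sol}(\ell,h)$, where $\ell=0$ and $h=s$ on $U$, $\ell=h=\xi$ on $\partial U$, and $\ell=h=0$ elsewhere.

**Lemma 2.**

(a) If $\xi$ is $s$-correct, its extension is $s$-correct on $U$.

(b) Let $f,g$ be extensions of any two boundary functions. Suppose $x\in U$ and $f(x)-g(x)=c>0$. Then some path in $U$, on which $f-g\ge c$, joins $x$ to a neighbour of $\partial U$.

*Proof.* (a) Let $f$ be the extension. Since $\ell\le u$, we have $F_{\ell,h}(u)\le u$, so $f\le u$.

Put $c=a-s$. Let $w=\min(u,f+c)$ on $U$ and $w=u$ elsewhere. Then $F(w)\le u$ everywhere, and $w\le f+c$ on $U\cup\partial U$. On $U$ it follows that $F(w)\le\min(F(f)+c,a)=f+c$. Thus $F(w)\le w$, and so $u\le w$.

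(b) Let $K$ be the component of $x$ in $\{v\in U:f(v)-g(v)\ge c\}$, and suppose all its neighbours lie in $U$. Let $w=g+c-1$ on $K$ and $w=f$ elsewhere. Then $w\le f$, and $w\le g+c-1$ on $K\cup\partial K$.

On $K$ we get $\min(F(w),s)\le\min(F(g),s)+c-1=w$. Off $K$, monotonicity shows that the clamped map defining $f$ sends $w$ to at most $f=w$. So this map sends $w$ below itself. As $w(x)<f(x)$, this contradicts the leastness of $f$. ∎

Two values in $[0,s]$ *conflict* if they differ by at least $3s/4$. A family of functions is *conflict-free on $Z$* if no two members take conflicting values at any point of $Z$. Put $s'=\lfloor s/4\rfloor+1$. Non-conflicting values differ by at most $s-s'$.

**Lemma 3 (rounding).** If a family $\mathcal C$ is conflict-free on $Z$ and has a member that is $s$-correct on $Z$, then $f'=\min(s',\min_{g\in\mathcal C}g)$ is $s'$-correct on $Z$.

*Proof.* Let $f$ be the correct member. Then $f'\le f\le u$. Where $f'=s'$, the required upper bound is just $u\le a$. Elsewhere $f\le f'+s-s'$, so $u\le f'+a-s'$. ∎

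## 3. Paths that carry little information

Let $\Lambda$ be a finite alphabet in which certain pairs of distinct letters are declared to conflict. Let $\mathcal G$ be a family of maps $Y\to\Lambda$. A *witness* is a set $X\subseteq Y$, with a conflicting pair assigned to each of its points, such that $\mathcal G$ realizes all $2^{|X|}$ choices from these pairs. We then say that $\mathcal G$ *shatters* $X$.

The next lemma applies the halving argument of [AHHM] to the notion of shattering in [ABCH].

**Lemma 4.** Suppose $\mathcal G$ shatters no set larger than $d$, and put $m=|Y||\Lambda|+1$. Then $\mathcal G$ splits into at most $2^{2d\log^2m}$ classes that are conflict-free on $Y$. They can be computed in space polynomial in $d$, $\log m$ and $\log|\mathcal G|$.

*Proof.* Let $\Phi(\mathcal G)\le m^{2d}$ count the witnesses, including the empty one. Let $\mathcal G_{x,\lambda}$ consist of the members with value $\lambda$ at $x$. If $\lambda$ and $\mu$ conflict, then

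$$\Phi(\mathcal G)\ge\Phi(\mathcal G_{x,\lambda})+\Phi(\mathcal G_{x,\mu}). \tag{2}$$

Indeed, the witnesses of either subfamily omit $x$, and each common witness extends to an additional witness containing $x$.

Encode $f\in\mathcal G$ as follows. If restricting the current family to the value $f(x)$ at some $x$ at least halves $\Phi$, record the first such pair $(x,f(x))$, restrict, and repeat. There are at most $2d\log m$ steps, so there are at most $m^{2d\log m}$ records.

Two functions with the same record stop at the same family. At every point, each of their two values retains more than half of its witnesses. By (2), these values do not conflict. ∎

For the rest of this section, $H$ is a connected multigraph drawn on the sphere, with vertex set $U\sqcup T$. Here $|U|\le n$, and $T$ consists of one to four *terminals*. The family $\mathcal F$ consists of functions $U\to[0,s]$, with $1\le s\le n$, and satisfies the maximum principle:

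> **(MP)** If $f,g\in\mathcal F$ and $f(x)-g(x)\ge c>0$, there is a path from $x$ to $T$ whose vertices, except the last, lie in $U$ and satisfy $f-g\ge c$.

**Proposition 5.** Every $p\in U$ is joined to a neighbour of $T$ by a path $\pi_p$ in $U$ on which $\mathcal F$ splits into $2^{O(\log^3n)}$ conflict-free classes. The path and the classes can be found in space polynomial in $\log n$ and $\log|\mathcal F|$.

Call a vertex *high* for $f$ if $f\ge3s/4$ there, and *low* if $f\le s/4$. Of two conflicting values, one is high and the other is low.

Let $Z$ be a subtree of $H[U]$. A *ray* for $f$ from $Z$ is a path from $Z$ to $T$ with at least one inner vertex, whose inner vertices lie in $U\setminus Z$ and are all high or all low.

Contract $Z$ to a vertex $z$. A *$k$-bundle* consists of $k$ internally disjoint rays to one terminal $t$, with the following properties. The first and last rays bound a closed disc, the *lens*, which contains no terminal other than $t$. The rays lie in order in the lens and alternate between low and high.

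### Shattering produces bundles

**Lemma 6.** There is an absolute constant $d_0$ with the following property. Let a subtree of $H[U]$ have vertex set $Z\sqcup Y$ and contain no neighbour of $T$. Suppose $\mathcal G\subseteq\mathcal F$ is conflict-free on $Z$ and shatters a set $X\subseteq Y$ of size $d_0$. Then some $g\in\mathcal G$ has a 40-bundle from this subtree, all of whose rays start in $Y$.

*Proof.* Call an edge $vt$, with $t\in T$, *high* for $g$ if a path of high vertices in $U\setminus Z$ joins $v$ to $Y$. Define low edges likewise. Each such edge ends a ray that starts in $Y$. Around a terminal, the high and low edges form maximal runs, where uncoloured edges are ignored.

Suppose first that some $g$ has at least 120 runs at some terminal $t$. Choose one ray for each run, and contract the subtree to $z$.

These rays are internally disjoint. If two high rays met, they would contain a cycle through $t$ that uses both of their last edges, avoids $z$, and is high apart from $t$. Low rays would leave $t$ on both sides of this cycle, and they could not both reach $z$. The argument for two low rays is the same.

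The rays divide the sphere into discs, at most three of which contain another terminal. Hence some 40 consecutive rays form a bundle.

Now suppose there are always fewer than 120 runs. We derive a contradiction by a parity argument of the kind used for pseudo-discs [BPR].

Draw a small circle around each terminal. For a given $g$, choose disjoint arcs on these circles, one for each run, meeting all the edges of that run. Define a subset $\mathrm{Hi}(g)$ of the sphere as the union of:

* the components meeting $Y$ of the subgraph induced by the high vertices of $U\setminus Z$;
* the high edges, truncated at the circles;
* the arcs of the high runs.

Define $\mathrm{Lo}(g)$ likewise. These two sets are disjoint.

For $S\subseteq X$, choose $g_S\in\mathcal G$ taking the larger witness value on $S$ and the smaller on $X\setminus S$. If $x\in S\setminus S'$, then (MP) gives a path from $x$ to $T$ with $g_S-g_{S'}\ge3s/4$. It avoids $Z$, since $\mathcal G$ is conflict-free there. Its vertices in $U$ and its last edge are high for $g_S$ and low for $g_{S'}$. Thus

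$$x\text{ is joined to }T\text{ by a path avoiding }\mathrm{Lo}(g_S)\cup\mathrm{Hi}(g_{S'}). \tag{3}$$

These paths also show that each $x\in X$ lies in a component of $\mathrm{Hi}(g_S)$ or $\mathrm{Lo}(g_S)$ that contains an arc. For each $S$ there are at most 480 such components. Number them, and choose a base point in each.

Fix curves in general position from one terminal to each of the others. The *parity* of a curve is its vector of crossing numbers with these curves, modulo 2. A closed curve of parity zero has the same winding number modulo 2 around all terminals.

For each $S$, label $x\in X$ by three data: its colour under $g_S$, the number of its component, and the parity of a chosen curve in that component from the base point to $x$. There are at most $q=2\cdot480\cdot8$ labels. Declare labels of opposite colours to conflict.

Any two of the $2^{d_0}$ labellings conflict somewhere. By Lemma 4, they shatter a set of size at least $d_0/(2\log^2(qd_0+1))$. Choose $d_0$ so that this exceeds $4q^2$. Then five shattered points $x_1,\dots,x_5$ have the same pair of witness labels.

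For each pair $e=\{i,j\}$, choose $g_e$ among the $g_S$ with the high label at $x_i,x_j$ and the low label at the other three points. Equality of the labels gives a curve $\alpha_e\subseteq\mathrm{Hi}(g_e)$ of parity zero from $x_i$ to $x_j$.

Let $e'=\{k,l\}$ be disjoint from $e$. There is likewise a curve $\beta\subseteq\mathrm{Lo}(g_{e'})$ of parity zero from $x_i$ to $x_j$. By (3), both $x_k$ and $x_l$ reach terminals without meeting the closed curve $\alpha_e+\beta$. This curve has parity zero, so its winding numbers around $x_k$ and $x_l$ agree modulo 2.

Perturb the curves slightly into general position. Then $\alpha_{e'}$ crosses $\alpha_e+\beta$ an even number of times. It misses $\beta$, so it crosses $\alpha_e$ an even number of times.

We have drawn $K_5$ so that every two independent edges cross evenly. This contradicts the Hanani–Tutte theorem [Tu]. ∎

### Bundles confine other bundles

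**Lemma 7.** Let $P_1,\dots,P_7$ be a bundle for $f\in\mathcal F$ from $Z$, with $P_1$ low and with lens $\Omega$. Extend $Z$ by an initial segment $Y$ of the inner vertices of $P_4$. Suppose $g\in\mathcal F$ has a 40-bundle from $Z\cup Y$ whose rays start in $Y$.

Then $g$ has a 7-bundle from $Z\cup Y$, beginning with a low ray, whose lens has at most half as many interior vertices as $\Omega$.

*Proof.* Contract $Z\cup Y$ to $z$. The rays of $g$ leave $z$ in the angle between $P_3$ and $P_5$. They are in cyclic order at $z$, so some 20 consecutive ones occur in linear order in this angle.

Follow each of these until it first meets the boundary of $\Omega$ again. By planarity, those reaching an inner vertex of $P_1$ come first, then those reaching $t$, then those reaching an inner vertex of $P_7$.

We claim that at most three are of the first kind. Otherwise three consecutive ones, $Q_1,Q_2,Q_3$, are high, low and high for $g$. On its way to $P_1$, the ray $Q_2$ meets $P_2$ at an inner vertex $x$. There $f$ is high and $g$ is low, so (MP) gives a path $\gamma$ from $x$ to $T$ with $f-g\ge s/2$.

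No vertex of $\gamma$ is low for $f$ or high for $g$. Hence $\gamma$ avoids the inner vertices of $P_1,P_3,Q_1,Q_3$.

The point $x$ is interior to two discs within $\Omega$:

* the disc $\Delta_1$ bounded by $P_1$ and $P_3$;
* the disc $\Delta_2$ bounded by the truncated rays $Q_1,Q_3$ and the part of $P_1$ between them.

The closed disc $\Delta_2$ contains no terminal. So $\gamma$ reaches its boundary, which it can do only at $z$. Until then it does not visit $t$, so it also stays inside $\Delta_1$. Its edge into $z$ therefore lies in both discs. This is impossible, because the discs occupy disjoint angles at $z$. The claim follows.

By symmetry, at most three rays are of the last kind. So 14 consecutive rays stay in $\Omega$ and end at $t$. Choose 13 consecutive ones beginning with a low ray. Rays 1–7 and rays 7–13 bound two lenses in $\Omega$ with disjoint interiors. Take the one with fewer interior vertices. ∎

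### Proof of Proposition 5

We maintain a tree $Z$, a partition of $\mathcal F$ into classes that are conflict-free on $Z$, and a path $P$ leading to $T$. Initially $Z$ is empty, there is one class, and $P$ is a shortest path from $p$ to $T$.

In one step, let $Y$ be the shortest initial segment of $P\setminus Z$ that contains either a neighbour of $T$ or a set of size $d_0$ shattered by some class. No class shatters $d_0+1$ points of $Y$. By Lemma 4, each class splits into $2^{O(\log^2n)}$ classes that are conflict-free on $Z\cup Y$.

If $Y$ contains a neighbour of $T$, stop and take $\pi_p$ inside the tree $Z\cup Y$.

Otherwise apply Lemma 6 to the class that shattered, obtaining a 40-bundle. From it, obtain a 7-bundle beginning with a low ray: arbitrarily in the first step, and by Lemma 7 afterwards. Replace $Z$ by $Z\cup Y$, and let $P$ be the middle ray.

A lens always has an interior vertex, and the number of these at least halves at each step. Hence there are $O(\log n)$ steps and $2^{O(\log^3n)}$ classes.

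To make the construction algorithmic, replace each middle ray by the lexicographically first shortest high ray with the same first edge. That ray is trapped between $P_3$ and $P_5$, so we still have a bundle with the same lens. The construction is then determined by a sequence of $O(\log n)$ pairs, each consisting of a function and an edge. Try all such sequences, and use the first that stops. ∎

## 4. Planar decompositions

Call a connected plane multigraph *triangulated* if all its faces have length at most three. Loops are allowed. Every planar graph can be triangulated by adding edges, and contracting trees preserves the property.

Suppose such a graph has $q\ge3$ vertices. Deleting an edge of a face of length at most two merges that face into a neighbouring face, whose length does not increase. Repeating this gives a *reduced* graph with $2q-4$ faces, each coming from a triangular face of the original. Adjacency between distinct vertices is unchanged.

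Reduction can be done in NC. Discard each loop with no vertex on one side, and keep one edge from each class of edges that pairwise bound vertex-free regions.

We use Miller's theorem [Mi]: a simple plane triangulation with $q$ weighted vertices has a simple cycle of length $O(\sqrt q)$ with at most $2/3$ of the weight strictly on each side, and such a cycle can be found in NC.

The *holes* of a connected set $U$ are the components of $G-U$. The next lemma is a version of divisions with few holes [KMS].

**Lemma 8.** Let a triangulated graph $G$ be partitioned into $\tau$ connected *cells*, and let $3\le R<\tau$. In NC one can find a set $S$ of $O(\tau/\sqrt R)$ cells such that each component left after removing them has at most $R$ cells and at most four holes.

*Proof.* First consider any partition of $G$ into $q\ge3$ connected weighted parts. We find $O(\sqrt q)$ parts with connected union whose removal leaves components with at most $2/3$ of the weight.

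Contract the parts and reduce, obtaining $M$. The second barycentric subdivision of $M$ is a simple triangulation with $O(q)$ vertices. Apply Miller's theorem to it. For each vertex of the cycle, take the smallest vertex, edge or face of $M$ containing it, and select its corners. The selected set is connected, and edges between unselected vertices avoid the cycle. This proves the assertion.

Now recurse, starting with $U=V$. Suppose $U$ has $q>R$ cells and $h\le4$ holes. Apply the assertion to the partition of $G$ into these cells and holes. If $h\le3$, give weight one to each cell and zero to each hole. If $h=4$, do the opposite. Let $C$ be the union of the selected parts. Add the selected cells to $S$, and recurse on each component $U'$ of $U\setminus C$.

Every hole of $U'$ contains either $C$ or a hole of $U$ lying in the same component of $G-C$ as $U'$. So $U'$ has at most four holes if $h\le3$, and at most three if $h=4$.

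The number of cells therefore drops by a factor of $2/3$ at least every second step. Charge each step by assigning $O(1/\sqrt q)$ to every cell of $U$. The charges to one cell sum to $O(1/\sqrt R)$. ∎

**Lemma 9.** Let $M$ be triangulated, with at most $n$ vertices, of which $b\ge3$ are designated as roots. Give each other vertex $v$ a path $\pi_v$ to the set of roots. Then there is a union $Z$ of $O(b\log n)$ of these paths such that every component left after removing $Z$ and the roots is adjacent to at most two roots.

*Proof.* We first construct a spanning forest, rooted at the roots, in which each path to a root is covered by $O(\log n)$ of the $\pi_v$. This is the path aggregation theorem of [CHHR]. We include a proof of the version needed.

By induction on $|A|$, we build a rooted forest containing a given set $A$ of non-roots. Choose disjoint nonempty root-free prefixes $\rho_v$ of $\pi_v$, for $v\in A$, of maximum total length. The vertex following $\rho_v$ is either a root or lies on another prefix $\rho_{\varphi(v)}$. The graph with edges $v\varphi(v)$ is 3-colourable, so it has an independent set $I$ with $|I|\ge|A|/3$. Take the forest for $A\setminus I$.

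For each root $w$, put $\rho_w=\{w\}$. For each $w$ that is a root or belongs to $A\setminus I$, form a tree from $\rho_w$ and the prefixes $\rho_v$, $v\in I$, that lead into it. These trees are disjoint and cover $A$. In each tree, give every vertex not yet in the forest its neighbour towards $w$ as its parent.

A new path uses at most two prefixes before entering the old forest. The induction has $O(\log n)$ levels, which gives the required forest.

Contract this forest and reduce, obtaining a graph $M_0$ on the roots. Its $2b-4$ faces come from triangular faces of $M$. Let $Z_0$ be the union of the forest paths from the corners of those faces to their roots. It is covered by a union $Z$ of $O(b\log n)$ paths $\pi_v$.

Put a new vertex in each of those faces, and join it by arcs to the three corners. The arcs form a plane graph $B$. It has one face for each edge of $M_0$, so each face of $B$ is incident with at most two roots.

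Undo the contraction, continuing the arcs without crossings alongside the forest paths to the roots. They then cross only edges incident with non-root vertices of $Z_0$. A connected set avoiding $Z$ and the roots therefore lies in one face of $B$, together with its edges to the roots. ∎

## 5. Proof of Theorem 1

By padding, assume that $n$ is large and that the number of vertices and the height are at most $n$. Fix

$$R=2^{\lceil(\log n)^{2/3}\rceil}$$

throughout the recursion. Consider an instance with $N$ vertices and height $a\ge1$. Triangulate its graph; the network ignores the added edges.

An *$s$-atlas* is a partition of $V$ into connected cells, with a list of functions into $[0,s]$ on each cell. Each list must contain an $s$-correct function, although we need not know which one. Correctness is pointwise, so correct functions on different cells can be combined.

A *round* is a collection of recursive calls, none of which depends on the answer to another.

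**Lemma 10.** Suppose we have an $s$-atlas with $\tau\ge R^3$ cells and lists of size at most $2^D$, where $D\ge R^2$. We can compute an $s'$-atlas with at most $\tau/R^{1/4}$ cells and lists of size at most $2^{12D}$.

This takes space $D^{O(1)}$, together with two rounds of calls on instances with at most $N/R$ vertices and height at most $a$.

*Proof.* We use the following consequence of Euler's formula.

> **(E)** Suppose a simple planar bipartite graph has $k$ vertices on one side, and every vertex on the other side has degree at least three. Then the other side has at most $2k$ vertices, and there are at most $6k$ edges.

*Step 1: divide.* Apply Lemma 8, and call the resulting components *patches*. Let $b_U$ be the number of cells of $S$ adjacent to a patch $U$. Call $U$ *good* if $|U|\le N/R$ and $b_U\le R$, and *bad* otherwise.

By (E), we have $\sum_{b_U\ge3}b_U\le6|S|$. So there are at most $R+6|S|/R$ bad patches, containing at most $R^2+6|S|$ cells.

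*Step 2: cut the good patches.* If $b_U\le2$, put $Z_U=\emptyset$. Otherwise, for every choice of listed functions on the adjacent cells, compute the extension to $U$. This is the first round.

We obtain a family $\mathcal F$ of at most $2^{RD}$ functions. One of them is $s$-correct, by Lemma 2(a). Contract the holes of $U$ to terminals. Lemma 2(b) gives (MP), so Proposition 5 supplies a path $\pi_v$ for every $v\in U$.

Enlarge the $b_U$ adjacent cells to a partition of $V\setminus U$ into $b_U$ connected sets, and contract these to roots. By Lemma 9, some union $Z_U\subseteq U$ of $O(b_U\log n)$ paths $\pi_v$ leaves every component of $U\setminus Z_U$ adjacent to at most two cells of $S$. Find such a union by exhaustive search.

The common refinement of the partitions belonging to these paths has $2^{O(R\log^4n)}\le2^D$ classes, all conflict-free on $Z_U$. Rounding each class by Lemma 3 gives a list on $Z_U$ containing an $s'$-correct function.

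Define the *cores* to be the cells of $S$, the cells of bad patches, and the components of the sets $Z_U$. Their number is

$$k=O(|S|\log n+R^2).$$

Each core has a list of size at most $2^D$ containing an $s'$-correct function. For an old cell, replace each listed $f$ by $\min(f,s')$. For a component of $Z_U$, restrict the list on $Z_U$.

*Step 3: form the new cells.* The remaining vertices form components $K$ of the sets $U\setminus Z_U$, with $U$ good. All outside neighbours of such a $K$ lie in cores.

If $K$ is adjacent to at least three cores, make it a new cell. By (E), there are at most $2k$ such cells. The set $\partial K$ lies in $Z_U$ and at most two cells of $S$. Extending all choices from their lists gives a list of size at most $2^{3D}$ on $K$.

Every other $K$ is adjacent to one or two cores. Join two cores if some $K$ is adjacent to exactly those two. This defines a simple planar graph. Orient it with outdegree at most 11 by repeatedly removing all vertices of degree at most 11; each repetition removes at least half of the vertices.

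Attach each such $K$ to its only adjacent core, or to the tail of the corresponding edge. A core together with its attached components is a new cell. To form its list, take every choice of listed functions on the core and its out-neighbours, and extend to the attached components. There are at most $2^{12D}$ choices.

All extensions in this step use $s'$ in place of $s$, and they form the second round. By Lemma 2(a), every new list contains an $s'$-correct function. The number of cells is at most

$$3k=O\!\left(\frac{\tau\log n}{\sqrt R}+R^2\right)\le\frac{\tau}{R^{1/4}}. \qquad ∎$$

### The algorithm

An instance of height zero is trivial. Otherwise, start with the $a$-atlas whose cells are single vertices and whose lists contain all values. Take $D=R^2$, and apply Lemma 10 until fewer than $R^3$ cells remain.

The number of applications is at most

$$L=\lceil4\log n/\log R\rceil=O((\log n)^{1/3}).$$

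We end with an $s$-atlas in which $s\ge\max(1,a/4^L)$ and $D\le12^LR^2=R^{O(1)}$.

Combining its lists gives $2^{R^{O(1)}}$ functions $f:V\to[0,s]$, one of which is $s$-correct. In one further round, compute

$$w_f=\mathrm{Sol}(f,f+a-s)$$

for all of them. These instances have height at most $a-s$. Output the pointwise minimum of those $w_f$ that satisfy $F(w_f)\le w_f$.

**Correctness.** Every retained $w_f$ is at least $u$. Suppose $f$ is correct. Then $u$ is a fixed point of the clamped map, so $w_f\le u$. Hence $F(w_f)\le u\le f+a-s$, and therefore

$$w_f=\max(f,F(w_f))\ge F(w_f).$$

So this $w_f$ is retained and equals $u$.

**Space.** Call the work between two rounds a *stage*. Each stage uses space $R^{O(1)}$ and produces tables of length $2^{R^{O(1)}}$. Let $\delta(N)$ bound the length of a chain of dependent stages, over all instances with at most $N$ vertices and height at most $n$.

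An instance makes at most $2L$ rounds of calls on at most $N/R$ vertices. It then makes a single round of calls that may have $N$ vertices, but whose height is smaller by a factor of at least $1-4^{-L}$. After $O(4^L\log n)$ such reductions the height is zero. Thus

$$\delta(N)\le O(L4^L\log n)\,\bigl(1+\delta(N/R)\bigr).$$

This recurrence has $O(L)$ levels, so

$$\delta(n)\le 2^{O(L^2+L\log\log n)}=R^{O(1)}.$$

We do not store the tables. Whenever a stage needs a bit of one, we recompute that bit. At most $\delta(n)$ stages are then active at once. Each keeps its own workspace and the indices identifying its recursive call, and it evaluates its network through at most $\delta(n)$ nested clampings. The total space is $(R\,\delta(n))^{O(1)}=2^{O((\log n)^{2/3})}$. ∎

## 6. Networks of height one

A network of height one is simply a monotone Boolean network, possibly with cycles. Say that a set $A$ *triggers* $v$ if $F(\mathbf 1_A)(v)=1$. The least fixed point is the least set $A_*$ that contains every vertex it triggers. A *source* is a vertex triggered by $\emptyset$.

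**Theorem 11.** Suppose the graph is planar and $F$ is computable in $\mathrm{NC}^1$. Then $A_*$ is computable in $\mathrm{NC}^3$. If there is only one source, it is computable in $\mathrm{NC}^2$.

*Proof.* **One source $p$.** We may assume that $G$ is connected. The set $A_*$ is connected too.

Let $P$ be an oriented simple path or cycle in the dual graph. Each edge it crosses has a left end and a right end. Let $N_P(v)$ be the set of left ends of the crossed edges whose right end is $v$. Call $P$ *valid* if no nonempty $N_P(v)$ triggers $v$.

A vertex $t$ lies outside $A_*$ exactly when some valid cycle has $p$ on its left and $t$ on its right. Indeed, the left side of such a cycle triggers nothing on the right, so it contains $A_*$. Conversely, the component of $t$ in $G-A_*$ has connected complement. Its boundary is therefore a simple dual cycle $B$, which is valid when oriented with $A_*$ on the left.

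Fix a spanning tree rooted at $p$. For each $v$, count the signed crossings of $P$ by the tree path from $p$ to $v$, with right-to-left counted positively. Let $\omega(P)$ be the sum over all $v$.

*Claim.* Each proper subpath $P$ of $B$ uniquely minimizes $\omega$ among valid simple paths with the same start and end.

Let $P'$ be another such path. For an edge $xy$, write $P(x,y)=1$ if $P$ crosses it with $x$ on the left, $-1$ if with $x$ on the right, and $0$ otherwise. Since $P'-P$ is closed, there is an integer function $\phi$ with $\phi(p)=0$ and

$$\phi(x)-\phi(y)=P'(x,y)-P(x,y).$$

Moreover, $\omega(P')-\omega(P)=\sum_v\phi(v)$, and $\phi=0$ only if $P'=P$. It suffices to prove $\phi\ge0$.

Order $A_*$ so that each vertex is triggered by earlier ones. Suppose $v$ is the first vertex with $\phi(v)<0$. The path $P$ crosses no edge within $A_*$. So every earlier neighbour of $v$ belongs to $N_{P'}(v)$, which contradicts the validity of $P'$.

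Thus $K=\{\phi<0\}$ avoids $A_*$. Consider an edge $xy$ with $x\notin K$ and $y\in K$. All left ends of $P$ lie in $A_*$, so $P(x,y)\ge0$. Hence $P'(x,y)=1$. If $K$ were nonempty, $P'$ would cross every edge of a cut and so contain a dual cycle. This proves the claim.

Store at most one valid simple path for each ordered pair of faces, starting with single edges of minimum weight. In each round, consider the stored paths and all concatenations of two of them. For each pair of faces, keep a valid simple one of minimum weight.

By the claim, after $j$ rounds the table contains every proper subpath of $B$ of length at most $2^j$. Each round is in $\mathrm{NC}^1$. After $O(\log n)$ rounds, test all cycles formed from one edge and a stored or empty path. This is an $\mathrm{NC}^2$ algorithm.

**Several sources.** Maintain a set $X\subseteq A_*$ and connected *seeds* $S_1,\dots,S_k\subseteq A_*$, such that every vertex triggered by $X$ lies in $X$ or in a seed. Initially $X$ is empty and the seeds are the individual sources.

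Grow $S_i$ to a set $Y_i$ by repeatedly adding any neighbour of $Y_i$ that is triggered by $X\cup Y_i$. Since $S_i$ is connected, this is a one-source problem. Solve all these problems in parallel.

Put $X'=X\cup\bigcup_i Y_i$, and let $W$ consist of the vertices outside $X'$ that it triggers. A vertex of $W$ is not triggered by $X$, so it has neighbours in $X'\setminus X$. They cannot all lie in one $Y_i$, since the vertex would then belong to $Y_i$.

Take as new seeds the components of $W\cup\bigcup_iY_i$ that meet $W$. The invariant holds for $X'$, and each new seed contains at least two of the $Y_i$. After $O(\log n)$ rounds no seeds remain, and $X=A_*$. ∎

*Proof of Theorem C.* For item 1, use Dhar's burning test [Dh]. The sink is the only source, and $v$ burns when $\sigma(v)$ plus its number of edges to burnt vertices reaches $\deg v$. A stable configuration is recurrent exactly when every vertex burns. A box together with its sink is planar.

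In item 2 each site topples at most once [FP], and there is at most one source. Item 3 is a threshold network, possibly with many sources.

For item 4, reject if the proposed configuration is unstable. Otherwise solve the Laplacian system for the toppling vector $x$ leading to it, in $\mathrm{NC}^2$ [Cs]. Reject unless $x$ is a nonnegative integer vector. With $F$ as in (1), we now have $F(x)\le x$, so $u\le x$.

Put $\ell=\max(x-1,0)$. We claim that $u=x$ exactly when $\mathrm{Sol}(\ell,x)=x$, which is a problem of height one.

The function $y=\mathrm{Sol}(\ell,x)$ satisfies $F(y)\le y$, so $u\le y\le x$. This gives one direction. Conversely, suppose $c=\max(x-u)\ge1$. Then $w=\min(x,u+c-1)$ satisfies $F(w)\le w$ and $\ell\le w\le x$, with $w\ne x$. Hence $y\le w$, and $y\ne x$. ∎

## 7. What remains open

The algorithm of Theorem A saves space and parallel time, but it does not run in polynomial time. We have not shown that unrestricted two-dimensional prediction is in NC. We also make no claim for non-planar neighbourhoods, such as the Moore neighbourhood.
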